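\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\bP}{\boldsymbol\Pi}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
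\allowdisplaybreaks

\begin{document}
\title{Global solutions to the rotating Euler equations\\ with large density variations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that fast rotation yields global smooth solutions to the 3D
density-dependent incompressible Euler equations with Coriolis force. The data
are localized and Gevrey regular. They need no symmetry, and neither the
velocity nor the variation of the density has to be small. The velocity decays
and scatters to a free inertial wave, and the density converges. This goes
beyond the constant-density theory of Guo, Pausader and Widmayer \cite{GPW} and
of Ren and Tian \cite{RT}.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the inhomogeneous incompressible Euler-Coriolis equations in $\R^3$,
\begin{equation}\label{eq:IEC}
\left\{\begin{array}{l}
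\partial_t\rho+u\cdot\nabla\rho=0,\\
\rho(\partial_tu+u\cdot\nabla u+\Omega\,e_3\times u)+\nabla p=0,\\
\nabla\cdot u=0.
\end{array}\right.
\end{equation}
Here $\rho>0$ is the density, $u$ the velocity, $p$ the pressure and
$\Omega\in\R$ the Coriolis parameter. For $\rho\equiv1$ and $|\Omega|$ large,
the dispersion of inertial waves gives global solutions. This was shown in
\cite{GPW} under axisymmetry and in \cite{RT} without it. A variable density
does not disperse, and its effect does not weaken as $|\Omega|$ grows: it stays
in place as a large coefficient in the linearized problem. Our aim is to prove
global regularity in this situation.

\begin{theorem}\label{thm:main}
Let $\rho_0>0$ with $\rho_0-1\in C_c^\infty(\R^3)$, and let $u_0$ be a
divergence free Schwartz vector field. Suppose that for some $1<\kappa_0<\frac43$
and some $C_0$,
\begin{equation}\label{eq:data}
\|\nabla^n(\rho_0-1)\|_{L^2}+\|\nabla^nu_0\|_{L^2}\le C_0^{n+1}(n!)^{\kappa_0},
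\qquad n\ge0.
\end{equation}
Then there is $\Omega_0$ such that, for $|\Omega|\ge\Omega_0$, the system
\eqref{eq:IEC} has a unique solution
$(\rho-1,u,\nabla p)\in C([0,\infty);H^\infty)$ with data $(\rho_0,u_0)$. The
support of $\rho(t)-1$ stays in a fixed ball, and
\begin{equation}\label{eq:decay}
\int_t^{2t}\|u(s)\|_{W^{1,\infty}}^2ds\lesssim|\Omega|^{-\frac32}t^{-1}\quad(t\ge1),
\qquad \sup_{t\ge0}\|\rho(t)-\rho_0\|_{C^{10}}\lesssim|\Omega|^{-\frac12}.
\end{equation}
Moreover, there are a density $\rho_\infty$ and an $L^2$ solution
$u_{\rm lin}$ of
\[
\partial_tu_{\rm lin}+\Omega\,e_3\times u_{\rm lin}+\nabla p_{\rm lin}=0,
\qquad\nabla\cdot u_{\rm lin}=0,
\]
such that
$\|\rho(t)-\rho_\infty\|_{C^{10}}+\|u(t)-u_{\rm lin}(t)\|_{L^2}\to0$ as
$t\to\infty$.
\end{theorem}

Some comments are in order.

\begin{enumerate}[(1)]
\item For constant density, long lifespans under fast rotation were obtained in
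\cite{Dut,KLT,GHPW}, before the global results \cite{GPW,RT}. The work closest
to ours is \cite{RT}. When $\rho_0\equiv1$ it is stronger than Theorem
\ref{thm:main}, since it needs only finite regularity and gives the rate
$t^{-1}$ at every time, whereas \eqref{eq:decay} gives that rate in mean square.
Its Fourier analysis relies on the linear part having constant coefficients.

\item The study of fast rotation for density-dependent incompressible fluids was
begun by Fanelli and Gallagher \cite{FG}, for viscous planar flows. See
\cite{CF} for MHD and \cite{Sb} for inviscid planar flows with nearly constant
density. Bravin and Fanelli \cite{BF} treat viscous flows in thin layers, and
describe the obstacles met in three dimensions when the density varies by order
one. To our knowledge, Theorem \ref{thm:main} is the first global existence
result for \eqref{eq:IEC} with general data of non-constant density. It appears
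to be new even when $\rho_0-1$ is small.

\item Without rotation, the local theory can be found in \cite{Dan}. In two
dimensions, global solutions are known for Gevrey perturbations of shear flows
\cite{CWZZ,Zhao} and in a scale invariant class \cite{Sul}. Finite time blow-up
of smooth solutions has recently been announced in two and three dimensions
\cite{B2,B3}.

\item As in \cite{FG,Sb,BF}, the model \eqref{eq:IEC} contains neither gravity
nor the centrifugal force. With variable density these forces cannot be absorbed
into the pressure. Thus Theorem \ref{thm:main} is not a statement on the
stability of rigid rotation in an inertial frame.

\item Gevrey regularity serves to control the Rayleigh-Taylor coupling between
$\nabla\rho$ and $\nabla p$ at very high frequencies. We do not claim that the
exponent $\frac43$ is optimal, and we do not know whether the theorem holds in
Sobolev spaces.
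\end{enumerate}

The proof has three main ingredients.

\begin{itemize}
\item \emph{A commuting field and a pointwise null structure.}

Normalize $\Omega=1$. We use the vector field method \cite{Kl} with dilation and
rotation, as in \cite{GHPW,GPW}, together with the quantity
\[
\eta=\curl(x_3u)+t(u+\partial_t^2u).
\]
It solves the linear constant-density equation whenever $u$ does. Near the
origin its leading part involves only time derivatives, so it tolerates a large
density. Up to a gradient and smaller terms, the nonlinearity is bounded
pointwise by $t^{-1}|\nabla u||\eta|$. The cancellation behind this bound is the
null structure between waves of equal wave number and helicity found by Ren and
Tian \cite{RT}. See \cite{PW,Lei} for related structures.

\item \emph{A uniform resolvent bound for arbitrary density.}

At a time frequency in $(-1,1)$ the pressure solves a wave equation in which
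$x_3$ plays the role of time, and we use an energy estimate in that direction.
At the thresholds $\pm1$ the equation degenerates into a family of planar Pauli
operators. We invert these and glue the inverses. This gives Kato smoothing
estimates \cite{Kato} with no smallness or spectral assumption on $\rho_0$.

\item \emph{Gevrey estimates with local smoothing.}

Differentiating the equations produces linear terms whose coefficients do not
decay. We absorb them by a sharp anisotropic smoothing estimate that allows for
the quasilinear transport. The same estimate controls the Rayleigh-Taylor
coupling up to $t^{1/4}$ derivatives. Beyond that order we use a decreasing
Gevrey radius, a standard device (see \cite{LO}).
\end{itemize}

\subsection{Organization of the article}

Section \ref{sec:over} sets up the norms and reduces Theorem \ref{thm:main} to a
bootstrap proposition. Section \ref{sec:non} contains the null structure and the
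estimate for $\eta$. The linear theory is developed in Section \ref{sec:lin}.
The decay bounds are improved in Section \ref{sec:decay} and the Gevrey bound in
Section \ref{sec:gev}. Two standard tools are proved in the appendix.

\section{Overview of the proof}\label{sec:over}

\paragraph{Notation.}
We write $x=(x_h,x_3)$, $Jv=e_3\times v$, $\omega=\curl u$ and
$\curl_hv=\partial_1v_2-\partial_2v_1$. The Leray projector is $\PP$, and
$\|\cdot\|$ is the spatial $L^2$ norm. The tensor $\nabla^nf$ consists of all
ordered derivatives of order $n$, so that
$|\nabla^n(fg)|\le\sum_j\binom nj|\nabla^jf||\nabla^{n-j}g|$. Linear estimates
are applied to tensors componentwise, with constants independent of $n$.
Pressures are normalized to lie in $\dot H^1\subset L^6$.

We fix a ball $B$ centered at $0$ with $\supp(\rho_0-1)\subset\frac12B$, and a
cutoff $\chi=\chi_1(x_h)\chi_2(x_3)\in C_c^\infty$ whose factors equal $1$ near
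the projections of $\overline B$. We put $w=\la x^{-3}$.

\paragraph{Important constants.}
Fix $\kappa\in[\frac54,\frac43)$ with $\kappa>\kappa_0$, and set
\[
\vartheta=2-\tfrac32\kappa\in(0,\tfrac18],\qquad\alpha=\vartheta/16,\qquad
\delta=N^{-1/2},\qquad\e=|\Omega|^{-1},\qquad\e_1=\e^{3/4}.
\]
The even integer $N$ is taken so large that $\delta\ll\alpha$, and then $\e$ is
taken small. Implicit constants may depend on $N$, $\kappa$ and the data, but
not on $\e$ or on time. A constant $C$ \emph{in an exponent} is always absolute.

\subsection{The unknowns}

After a reflection we may assume $\Omega>0$. Replace $(\rho,u,p)(t)$ by
$(\rho,\e u,\e^2p)(\e(t-1))$. Then $\Omega=1$, and the data
$(\rho_0,\e u_0)$ are given at $t=1$. Put
\[
b=1/\rho,\qquad\phi=\log b,\qquad W=\nabla\phi,\qquad\pi=bp,
\]
and let $\phi_0,W_0$ be the initial values. Since $b\nabla p=\nabla\pi-\pi W$,
\begin{equation}\label{eq:main}
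\partial_tu+Ju+\nabla\pi=f:=\pi W-u\cdot\nabla u,\qquad
\partial_t\phi+u\cdot\nabla\phi=0.
\end{equation}
The range of $\rho$ and the energy $\|\sqrt\rho\,u\|^2$ are conserved. In
particular $\|u\|\lesssim\e$.

Let $\cC=(-\Delta)^{-1}\curl$ and $L=\partial_3\cC$. On divergence free fields,
$\curl\cC=1$, $L=-\PP J$ and $L^2=-\partial_3^2\Delta^{-1}$. Therefore
\begin{equation}\label{eq:proj}
\partial_tu=Lu+\PP f,\qquad\pi=\Delta^{-1}\dv f-(\cC u)_3.
\end{equation}
With the helical projections $\PP_\pm=\frac12(1\pm|D|^{-1}\curl)\PP$ (see
\cite{LLZ,RT}) and $\Lambda(\xi)=\xi_3/|\xi|$, one has
$e^{tL}\PP=\sum_\pm e^{\pm it\Lambda(D)}\PP_\pm$.

\subsection{Vector fields}

Let $S=x\cdot\nabla$ and $R_j=e_j\cdot(x\times\nabla)$, and let $\Gamma$ stand
for any of $\partial_1,\partial_2,\partial_3,S,R_3$. We write $\Gamma^{\le k}F$
for the collection of all products of at most $k$ of these fields applied to
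$F$. The Lie derivatives $\cR_jv=R_jv-e_j\times v$ commute with $\PP$ and
$\cC$. The operators $\partial_j,S,\cR_3$ commute with $\PP$ and $L$. Define
\[
V=\nabla\Delta^{-1}(1-\Delta)^{-2}u,\qquad U=\Gamma^{\le10}V.
\]
Thus $|\Gamma^{\le5}u|+|\Gamma^{\le6}\nabla\Delta^{-1}u|\lesssim|U|$. If
$\cK(t)$ is the kernel of $\nabla\Delta^{-1}(1-\Delta)^{-2}e^{tL}\PP$, then
\begin{equation}\label{eq:duh}
V(t)=\cK(t-1)*u(1)+\int_1^t\cK(t-s)*f(s)\,ds.
\end{equation}
Moving a field $\Gamma$ past $\cK(t)*$ produces only constant matrices and
factors $(1-\Delta)^{-1}$, which are bounded on every $L^p$.

\subsection{Choice of norms}

A smooth weight $m(\xi)>0$ is \emph{admissible} if $|\partial^am|\lesssim_am$
and $m(\xi+\zeta)\lesssim m(\xi)\la\zeta^{10}$. We put
$\|F\|_{H(m)}=\|m(D)F\|$. Multiplication by a function $a$ has norm
$\lesssim\|\la\zeta^{10}\hat a\|_{L^1}\lesssim\|a\|_{H^{12}}$ on $H(m)$, and
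$\|\la x^rF\|_{H(m)}\sim\|\la x^rm(D)F\|$ by the symbolic calculus. Estimates on
$H(m)$ will depend on $m$ only through its admissibility constants. Set
\[
\mu(\xi)=\la{\xi_h}^{1/2}\la\xi^{-1},\qquad X=H(\la\xi^{1/2}\mu),\qquad
Y=H(\la\xi^{1/2}/\mu).
\]
Then
\begin{equation}\label{eq:XY}
X\subset H^{-1/2},\qquad H^{3/2}\subset Y\subset H^1,\qquad
|\la{\partial_jF_1,F_2}|\le\|F_1\|_X\|F_2\|_Y.
\end{equation}

Consider a smooth solution on $[1,T_*]$. For $T\in\{1,2,4,\dots\}$ let
$I_T=[T,2T)\cap[1,T_*]$, and abbreviate $L^p(I_T;Z)$ to $L^p_TZ$. Decay is
measured by
\[
h(t)=\|U\|_{L^\infty},\qquad g(t)=\|w\pi\|_{H^{14}}+\|wu_3\|_{H^2}.
\]
For $t\in I_T$ and $n\ge N$ define
\begin{gather}
\gamma=\frac13\Big(\frac1T+\frac{Th^2}{\e_1^2}+\frac{T^{2-4\alpha}g^2}{\e_1^2}\Big),
\qquad\lambda(t)=\Big(\frac\e T\Big)^\delta2^{-\delta\int_T^t\gamma},\label{eq:gamma}\\
c_n=\lambda^{n-N}\Big(\frac{N!}{n!}\Big)^\kappa,\qquad
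\sigma_n=\e^{1/4}\,\frac{n+T^{1/4}}T.\nonumber
\end{gather}
The Gevrey energy is
\[
\cE=\e^{1/2}+\sum_{n\ge N}(E_n^2+A_n^2),\qquad
E_n=c_n\|\sqrt\rho\,\nabla^nu\|,\quad A_n=\sigma_nc_n\|\nabla^n\phi\|.
\]

\subsection{The key bootstrap argument}

\begin{proposition}\label{prop:boot}
Let $\e$ be small. Suppose that for every dyadic $T\le T_*$ and every
$t\in I_T$,
\begin{gather}
\|h\|_{L^2(I_T)}+\|h\|_{L^\infty(I_T)}\le\e_1T^{-1/2},\label{B1}\tag{B1}\\
\|\la x^{-1}U\|_{L^2_TL^2}\le\e_1T^{-1/2+\alpha},\label{B2}\tag{B2}\\
\|g\|_{L^2(I_T)}\le\e_1T^{-1+2\alpha},\label{B3}\tag{B3}\\
\supp\phi(t)\subset B,\qquad\|\phi(t)-\phi_0\|_{H^{20}}\le\e^{1/4},\label{B4}\tag{B4}\\
\cE(t)\le T.\label{B5}\tag{B5}
\end{gather}
Then \eqref{B1}--\eqref{B3} hold with $\e^{9/10}$ in place of $\e_1$, and
\[
\supp\phi(t)\subset\tfrac34B,\qquad\|\phi(t)-\phi_0\|_{H^{20}}\lesssim\e^{1/2},
\qquad\cE(t)\lesssim\e^{1/2}T.
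\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} from Proposition \ref{prop:boot}]
The energy method gives a unique maximal solution in $C_tH^\infty$, which
continues as long as $\|(\rho-1,u)\|_{H^N}$ stays bounded. See \cite{Dan}; the
Coriolis term has order zero and does not affect the argument. The same method
propagates the property that $x^a\partial^{a'}u\in L^2$ for $|a|\le|a'|$,
because $\pi W$ has compact support and the iterated commutators of the fields
$x_i\partial_j$ with $\PP$ are multipliers of order zero. By Lemma
\ref{lem:persist} the solution stays in the Gevrey class of order
$\kappa_0<\kappa$. Hence all the norms and series in this paper are finite a
priori.

The quantities in \eqref{B1}--\eqref{B5} are continuous between dyadic times.
By \eqref{B1} and \eqref{B3} we have $\int_{I_T}\gamma\le1$, so $\lambda$,
$\sigma_n$ and $\cE$ can only jump downward at dyadic times. Since
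$h(1)\lesssim\e$ and $\cE(1)\lesssim\e^{1/2}$, a continuity argument shows that
the solution is global and satisfies the improved bounds. Undoing the scaling
gives \eqref{eq:decay}.

The density converges by \eqref{eq:cauchy} below. Finally, \eqref{B3}, Lemma
\ref{lem:null} and \eqref{eq:N} show that $\PP f\in L^1([1,\infty);L^2)$. Hence
$e^{-tL}u(t)$ converges in $L^2$.
\end{proof}

From now on \eqref{B1}--\eqref{B5} are assumed. The improvements are given by
Lemmas \ref{lem:pressure}, \ref{lem:velocity}, \ref{lem:density} and
\ref{lem:gevrey}. The phrase ``by interpolation'' refers to Lemma
\ref{lem:interp}, or to its usual version for Sobolev spaces. In each use the
top order norm is $O((T/\e)^C)$, so a bounded number of derivatives costs a
factor $(T/\e)^{C/N}$. This is much smaller than $(T/\e)^\delta$.

\section{Structure of the nonlinearity}\label{sec:non}

\subsection{Basic energy estimates}

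\begin{lemma}\label{lem:basic}
On $I_T$ we have
\begin{gather}
\|\phi\|_{H^N}+\|\nabla p\|_{H^{N-1}}+\|\Gamma^{\le N-1}(u,V)\|\lesssim(T/\e)^C,\label{eq:crude}\\
\|U\|+\|\partial_tu\|_{H^1}\lesssim\e^{2/3}T^\delta,\label{eq:U}\\
\|f\|_{L^2_TH^2}+\|\partial_tf\|_{L^2_TL^2}+\|\partial_tp\|_{L^2_TH^1(B)}
\lesssim\e^{2/3}T^{-1/2+\delta}.\label{eq:f}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{B5}, $\|(u,\phi)\|_{H^N}\lesssim(T/\e)^2$. The pressure solves
$\dv(b\nabla p)=-\dv F$ with $F=Ju+u\cdot\nabla u$. By \eqref{B4} it obeys the
tame elliptic estimate
$\|\nabla p\|_{H^k}\lesssim\|F\|_{H^k}+\|\phi\|_{H^k}\|F\|_{H^2}$. This bounds
$\nabla p$, and hence $\Gamma^{\le N-1}(\pi W)$, which is supported in $B$.

Apply products of $\partial_j,S,\cR_3$ to \eqref{eq:proj}. The commutator of $k$
fields with $u\cdot\nabla$, applied to $u$, is a sum of products
$\Gamma^{\le i}u\,\Gamma^{\le j}u$ with $i+j=k+1$ and $1\le i,j\le k$. By
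\eqref{eq:GN} its norm is $O(h\|\Gamma^{\le k}u\|)$. Since
$\int_{I_T}h\le\e_1$, Gronwall's inequality gives the bound for $u$ in
\eqref{eq:crude}. By \eqref{eq:duh} and Sobolev embedding,
\[
\|\Gamma^{\le k}V(t)\|\lesssim\e+\int_1^t
\big(\|\Gamma^{\le k}(u\otimes u)\|+\|\Gamma^{\le k}(\pi W)\|_{L^{6/5}}\big)ds.
\]
For $k=N-1$ this completes \eqref{eq:crude}. For $k=0$ it gives
$\|V\|\lesssim\e_1\log2T$, and the bound for $U$ follows by interpolation.

Likewise $\|u\|_{H^{10}}\lesssim\e(T/\e)^{C/N}$. Differentiating the equations
and the elliptic problem in time, we obtain
\[
\|\partial_tu\|_{H^1}+\sum_{j\le4}\|\partial_t^j\nabla p\|\lesssim\e(T/\e)^\delta.
\]
This gives \eqref{eq:U}, and the bound for $\partial_tp$ when $T=1$. For
$T\ge2$ we interpolate in time on $I_{T/2}\cup I_T$ and use \eqref{B3}:
\[
\|\partial_tp\|_{L^2_TH^1(B)}\lesssim(\e_1T^{-1+2\alpha})^{3/4}
(\e^{2/3}T^{1/2+\delta})^{1/4}\lesssim\e^{2/3}T^{-1/2}.
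\]
The rest of \eqref{eq:f} follows from $\|f\|_{H^2}\lesssim g+h\|U\|$ and
$\|\partial_tf\|\lesssim\|\partial_tp\|_{H^1(B)}+hg+h\|\partial_tu\|_{H^1}$.
\end{proof}

\subsection{Null type structures}

Let $\theta(x)=|x_h|^2/\la x^2$. For smooth $F$ and $A$ we claim that
\begin{align}
|\partial_3F|&\lesssim\la{x_h}\la x^{-1}|\Gamma F|,\label{eq:n1}\\
|\curl A\cdot\nabla F|&\lesssim\la{x_h}^{-1}|\Gamma A||\Gamma F|,\label{eq:n2}\\
|\partial_3^2F-\theta\Delta F|&\lesssim\la x^{-1}|\Gamma\nabla F|.\label{eq:n3}
\end{align}
The first follows from $x_3\partial_3=S-x_h\cdot\nabla_h$. For the second, write
$\curl A\cdot\nabla F=\sum_ke_k\cdot(\nabla F\times\nabla A_k)$. In the spherical
frame two of the three components of a gradient are $|x|^{-1}S$ and
$|x_h|^{-1}R_3$, and each term of a cross product contains one of them. The
third follows from the identity
\[
\la x^2(\partial_3^2-\theta\Delta)F=\partial_3^2F+x_3S\partial_3F
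-x_h\cdot S\nabla_hF-x_h^\perp\cdot R_3\nabla_hF,
\]
where $x_h^\perp=(-x_2,x_1)$.

By \eqref{eq:proj}, $\partial_t^2u=L^2u+r$ with $r=L\PP f+\PP\partial_tf$. Define
\[
\eta=\curl(x_3u)+t(u+\partial_t^2u),\qquad G=|\eta|+G_0,\qquad
G_0=|U|+\frac{t|U|}{\la x}+t|r|.
\]
By \eqref{B2} and Lemma \ref{lem:basic},
\begin{equation}\label{eq:G0}
\|G_0\|_{L^2_TL^2}\lesssim\e^{2/3}T^{1/2+\alpha}.
\end{equation}

\begin{lemma}\label{lem:null}
Let $\Theta=\frac12(1-\theta)|u|^2$ and $\cN=u\cdot\nabla u-\nabla\Theta$. Then
\[
|\cN|\lesssim\frac{|U|\,G}{t+|x|},\qquad
|L^2u\cdot\nabla u|+|Lu\cdot\nabla Lu|\lesssim\frac{|U|^2}{\la x}.
\]
\end{lemma}

\begin{proof}
Since $u\cdot\nabla u=\omega\times u+\frac12\nabla|u|^2$,
\[
\cN=\theta\,u\cdot\nabla u+\tfrac12|u|^2\nabla\theta+(1-\theta)\,\omega\times u.
\]
By \eqref{eq:n2} with $A=\cC u$, the first two terms are $O(\la x^{-1}|U|^2)$,
which is acceptable. By \eqref{eq:n3},
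\begin{equation}\label{eq:L2}
L^2u=-\theta u+O(\la x^{-1}|U|).
\end{equation}
As $\curl(x_3u)=x_3\omega+Ju$, the vector $z=x_3\omega+t(1-\theta)u$ satisfies
$|z|\lesssim G$. Now
\[
t(1-\theta)\,\omega\times u=\omega\times z,\qquad x_3\,\omega\times u=z\times u,
\]
and $\la x(1-\theta)\le\la{x_3}$. This proves the first bound.

The bound for $L^2u\cdot\nabla u$ follows from \eqref{eq:L2} and \eqref{eq:n2}.
For the last term apply \eqref{eq:n2} with $A=-\partial_3\Delta^{-1}u$ and
$F=Lu=\partial_3\cC u$. By \eqref{eq:n1},
$|\Gamma Lu|\lesssim|\partial_3\Gamma^{\le1}\cC u|\lesssim\la{x_h}\la x^{-1}|U|$.
\end{proof}

\subsection{The estimate for $\eta$}

\begin{lemma}\label{lem:eta}
On $I_T$ we have $\|\eta\|\lesssim\e^{2/3}T^\alpha$. Consequently
\begin{equation}\label{eq:N}
\begin{gathered}
\|G\|_{L^2_TL^2}\lesssim\e^{2/3}T^{1/2+\alpha},\qquad
\|\cN\|_{L^2_TL^1}\lesssim\e T^{-1/2+\alpha+\delta},\\
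\|(t+|x|)\cN\|_{L^1_TL^2\cap L^2_TL^2}\lesssim\e T^\alpha.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Write $(\partial_t+J)u=\Phi$, so that $\Phi=-Q-b\nabla p$ with
$Q=u\cdot\nabla u$. From $\curl Ju=-\partial_3u$ and
$J\omega=\nabla u_3-\partial_3u$ we get
\begin{gather*}
(\partial_t+J)(x_3\omega)=\nabla(x_3u_3)-u_3e_3+x_3\curl\Phi,\\
(\partial_t+J)Ju=J\Phi,\qquad u+u_{tt}=u_3e_3-J\Phi+\Phi_t.
\end{gather*}
Therefore
\begin{equation}\label{eq:eta}
(\partial_t+J)\eta=\nabla(x_3u_3)+x_3\curl\Phi+\Phi_t+t(\Phi+\Phi_{tt}).
\end{equation}
We test this equation with $\rho\eta$. Since $\dv\eta=0$, terms of the form
$b\nabla(\cdot)$ may be discarded.

Consider first the terms containing $Q$. With
$\zeta=\eta-Ju=x_3\omega+tu+tu_{tt}$ and
$\curl Q=u\cdot\nabla\omega-\omega\cdot\nabla u$, we find
\[
x_3\curl Q+t(Q+Q_{tt})=u\cdot\nabla\zeta-\zeta\cdot\nabla u-u_3\omega
+t(Q+2u_{tt}\cdot\nabla u+2u_t\cdot\nabla u_t).
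\]
Insert $Q=\cN+b\nabla\Theta+(1-b)\nabla\Theta$, $u_t=Lu+\PP f$ and
$u_{tt}=L^2u+r$, and apply Lemma \ref{lem:null}. After adding $Q_t$, these terms
equal $u\cdot\nabla\eta+b\nabla(t\Theta)$ up to an error of $L^2$ norm
\[
\lesssim h\|G\|+h\|u_t\|_{H^1}+th^2+t\|f\|_{H^2}^2.
\]

Modulo $b\nabla(\cdot)$, the other terms on the right of \eqref{eq:eta} are
\[
(1-b)\nabla(x_3u_3)-x_3\nabla b\times\nabla p-b_t\nabla p
-t(2b_t\nabla p_t+b_{tt}\nabla p).
\]
They are supported in $B$, and $|b_t|\lesssim h$,
$|b_{tt}|\lesssim h+\|f\|_{H^2}$. By \eqref{B1}, \eqref{B3} and \eqref{eq:f},
their norm in $L^1_TL^2$ is $O(\e^{2/3}T^\alpha)$. Using also \eqref{eq:G0}, we
conclude that
\[
\sup_{I_T}\|\sqrt\rho\,\eta\|\le(1+O(\e_1))\|\sqrt\rho\,\eta(T)\|
+O(\e^{2/3}T^\alpha).
\]
Since $\|\eta(1)\|\lesssim\e$, induction on $T$ proves the first claim. Then
\eqref{eq:N} follows from Lemma \ref{lem:null}, \eqref{B1}, \eqref{eq:U} and
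\eqref{eq:G0}.
\end{proof}

\section{Linear dispersion}\label{sec:lin}

\subsection{Kernel estimates}

Let $\varpi(x)=\la{x_h}^{-1/2}+\la{x_3}^{-1/2}$ and
$\|F\|_*=\sup_y\|\varpi(\cdot-y)F\|$.

\begin{lemma}\label{lem:kernel}
For $t\ge0$ we have $\|\cK(t)\|\lesssim1$ and
\[
|\cK(t,x)|\lesssim\frac{\varpi(x)}{\la t},\qquad
\sup_y\big\||\cdot-y|^{-1}\cK(t)\big\|\lesssim\frac{\log(2+t)}{\la t},\qquad
\|\cK(t)\|_*\lesssim\la t^{-1/6}.
\]
\end{lemma}

\begin{proof}
A dyadic decomposition gives
$\cK=\sum_{j\in\mathbb Z}2^{2j}\la{2^j}^{-4}k_j(t,2^jx)$, where each entry of
$k_j$ is a sum of two functions
\[
k(t,x)=\int_{1/2}^2\psi(\varrho)\int_{\mathbb S^2}
e^{i(\varrho x\pm te_3)\cdot\nu}a(\nu)\,d\nu\,d\varrho,
\]
with $\psi\in C_c^\infty$ and $a$ smooth, uniformly in $j$. After rescaling, the
sum over $j$ converges in each of the four norms. So it suffices to treat $k$,
and we may assume $t\ge2$. Plancherel's theorem gives $\|k\|\lesssim1$.

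Put $z=\varrho x\pm te_3$. The inner integral equals
$e^{i|z|}a_+(z)+e^{-i|z|}a_-(z)$, where
$|a_\pm|+\la z|\nabla a_\pm|\lesssim\la z^{-1}$. The phase $|z|$ is convex in
$\varrho$.

\smallskip\emph{Case 1. $|x|\gg t$.} Integration by parts in $\xi$ gives
$|k|\lesssim\la x^{-10}$.

\smallskip\emph{Case 2. $|x|\sim t$.} The point $z$ moves with speed $|x|$ along
a line at distance $d_0\sim|x_h|$ from the origin. In terms of arclength $\ell$
the phase is $(d_0^2+\ell^2)^{1/2}$. The amplitude has supremum and total
variation $O(\la{d_0}^{-1})$. We estimate trivially on
$|\ell|\le\la{d_0}^{1/2}$. Elsewhere the derivative of the phase is
$\gtrsim\la{d_0}^{-1/2}$, and van der Corput's lemma applies. Thus
$|k|\lesssim t^{-1}\la{x_h}^{-1/2}$.

\smallskip\emph{Case 3. $|x|\ll t$.} Now $|z|\sim t$ and
$\partial_\varrho^2|z|\sim d:=|x_h|^2/t$. Also
$|\partial_\varrho|z||\gtrsim|x_3|$ if $|x_3|\gg d$. By van der Corput's lemma,
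$|k|\lesssim t^{-1}\la d^{-1/2}$, and $|k|\lesssim t^{-1}\la{x_3}^{-1}$ if
$|x_3|\gg d$. In this region, therefore, $|k|\lesssim t^{-1}\la{x_3}^{-1/2}$ and
$\|k\|_{L^2_{x_3}}\lesssim t^{-1}$.

\smallskip
This proves the pointwise bound. For the second bound, use the pointwise bound
on $|x-y|\le1$. On the complement use
\[
\int_{|x|\lesssim t}|x-y|^{-2}\la{x_h}^{-1}dx
+\int_{|x_h|\le t}\la{x_h-y_h}^{-2}dx_h\lesssim\log t
\]
in Cases 2 and 3 respectively. For the last bound let $Z=t^{1/3}$. By the three
cases, the integral of $|k|^2$ over $\{|x_h-y_h|\le Z\}\cup\{|x_3-y_3|\le Z\}$
is $\lesssim t^{-1}(Z^2+Z\log t)$. Outside this set
$\varpi(x-y)\lesssim Z^{-1/2}$.
\end{proof}

\subsection{Local smoothing for constant density}

On an interval $I=[t_0,t_1]$ and for $\nu\ge0$, put
\[
\bD_\nu F=\int_{t_0}^te^{(t-s)(L-\nu)}\PP F(s)\,ds,\qquad
\bP_\nu F=\Delta^{-1}\dv F-(\cC\bD_\nu F)_3.
\]
These are the velocity and the pressure for
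$(\partial_t+\nu+J)v+\nabla q=F$, $\dv v=0$, $v(t_0)=0$. We omit the subscript
when $\nu=0$. For admissible $m$ write
\[
[v]_m=\|\la x^{-2}v\|_{H(m\mu)}+\|\la x^{-2}(\cC v)_3\|_{H(m/\mu)}
+\|\la x^{-2}\nabla\Delta^{-1}v\|_{H(m)}.
\]

\begin{lemma}\label{lem:kato}
We have $\|[e^{tL}\PP F]_m\|_{L^2(\R)}\lesssim\|F\|_{H(m)}$. Moreover,
$\|[\bD_\nu F]_m\|_{L^2(I)}$ is bounded by a constant times each of
\[
\|F\|_{L^1(I;H(m))},\qquad\nu^{-1/2}\|F\|_{L^2(I;H(m))},\qquad
\log(2+|I|)\|\la x^2F\|_{L^2(I;H(m/\mu))}.
\]
\end{lemma}

\begin{proof}
We may take $m=1$. The three symbols in $[\cdot]_1$ are $O(|\xi|^{-1})$ for
$|\xi|\le2$ and $O(\mu)$ for $|\xi|\ge2$. As in \cite{KPV}, we use $\Lambda$ as
a variable of integration and apply Plancherel's theorem in $t$. There are three
regions.

On $|\xi|\le2$, spherical coordinates give
$d\xi=|\xi|^2d|\xi|\,d\varphi\,d\Lambda$, and Cauchy-Schwarz yields a bound in
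$L^\infty_xL^2_t$.

On $|\xi_h|\ge1$ we have $|\nabla\Lambda|=|\xi_h||\xi|^{-2}\sim\mu^2$. On the
part where $|\partial_j\Lambda|\gtrsim\mu^2$ we replace the variable $\xi_j$ by
$\Lambda$, which is at most two-to-one. This gives a bound in
$L^\infty_{x_j}L^2$, with $L^2$ taken in $t$ and the other two variables.

On $|\xi_h|\le1$, $|\xi|\ge2$, we fix $\xi_3$. Then
$d\xi_h=|\xi|^3|\xi_3|^{-1}d\Lambda\,d\varphi\sim\mu^{-2}d\Lambda\,d\varphi$,
which gives a bound in $L^\infty_{x_h}L^2_{t,x_3}$. The first claim follows.

The first bound for $\bD_\nu$ is Minkowski's inequality. The second follows from
Cauchy-Schwarz in $s$ and Fubini. For the third, cover the part of $\{s<t\}$
away from the diagonal by $O(\log(2+|I|))$ generations of dyadic squares
$I'\times I''$. The squares of one generation have disjoint projections. On each
square the operator factors through $L^2$ at a time between $I'$ and $I''$, so
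it is bounded by the first claim and its dual. The remaining part, where
$t-s\lesssim1$, is bounded by Hardy's inequality and $\mu\le1$.
\end{proof}

Under the Laplace transform in time, $\bP_\nu$ becomes $\Pi(\tau+\nu)$. Here
$q=\Pi(\tau)F$ is the pressure for $(\tau+J)v+\nabla q=F$, $\dv v=0$.
Eliminating $v$ gives
\begin{equation}\label{eq:Pi}
\begin{gathered}
\Pi(\tau)F=\mathcal P^{-1}\big(\tau^2\dv_hF_h+\tau\curl_hF+(1+\tau^2)\partial_3F_3\big),\\
\mathcal P=\tau^2\Delta_h+(1+\tau^2)\partial_3^2.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:free}
The operator $\la x^{-2}\Pi(\tau)\la x^{-2}$ is bounded on $H(m)$, uniformly in
$\Re\tau>0$.
\end{lemma}

\begin{proof}
Again take $m=1$. Following \cite{Ag}, fix $j$ and take the Fourier transform in
the other two variables. Each of $\tau^2\partial_j\mathcal P^{-1}$ $(j=1,2)$ and
$(1+\tau^2)\partial_3\mathcal P^{-1}$ becomes
$\partial_j(\partial_j^2-k^2)^{-1}$ with $\Re k>0$. Its kernel
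$\frac12\operatorname{sgn}(x_j)e^{-k|x_j|}$ is bounded, so the operator maps
$L^1_{x_j}L^2$ to $L^\infty_{x_j}L^2$. This also handles
$\tau\nabla_h\mathcal P^{-1}$ when $|\tau|\ge\frac12$. When
$|\tau|\le\frac12$, the kernel of that operator in $x_3$ is bounded by
$|1+\tau^2|^{-1/2}\lesssim1$.
\end{proof}

\subsection{The resolvent for large density variations}

\begin{proposition}\label{prop:res}
Let $\cT(\tau)y=\chi\Pi(\tau)(yW_0)$. For admissible $m$, the operator
$1-\cT(\tau)$ is invertible on $H(m)$, with inverse bounded uniformly in
$\Re\tau>0$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Reductions. Consider
\begin{equation}\label{eq:stat}
(\tau+J)v+\nabla q-qW_0=F,\qquad\dv v=0,\qquad\supp F\subset B.
\end{equation}
The field $\nabla q-qW_0=\rho_0^{-1}\nabla(\rho_0q)$ is orthogonal in
$L^2(\rho_0dx)$ to divergence free fields, and such fields fill the orthogonal
complement. The compression of $J$ to divergence free fields is skew-adjoint of
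norm at most $1$. So \eqref{eq:stat} is uniquely solvable, and
\begin{equation}\label{eq:triv}
\begin{gathered}
\operatorname{dist}(\tau,[-i,i])\|v\|\lesssim\|F\|,\qquad
\|\nabla q\|\lesssim\|v\|+\|F\|,\\
\Re\tau\,\|\sqrt{\rho_0}\,v\|^2=\Re\la{\rho_0F,v}.
\end{gathered}
\end{equation}
The equation $(1-\cT)y=y_0$ is equivalent to $y=y_0+\chi q$, where $q$ solves
\eqref{eq:stat} with $F=y_0W_0$. Thus $1-\cT$ is invertible on $L^2$.

It suffices to bound the inverse, for each $\tau$, on $H(m_0)$ with either
$m_0=1$ or $m_0=\la{\xi_h}^{1/2}$. Indeed, by Lemma \ref{lem:free} all iterated
commutators of $\cT$ with derivatives are uniformly bounded on $H(m_0)$. The
same then holds for $(1-\cT)^{-1}$. Its block between two unit frequency cubes
at distance $R$ therefore has $L^2$ norm $O(\la R^{-M})$ for every $M$, and
Schur's test gives the bound on every admissible $H(m)$.

Let $d>0$ be a small number, to be fixed in Step 4. If
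$\operatorname{dist}(\tau,[-i,i])\ge d$, then \eqref{eq:triv} suffices.
Otherwise either $|\Im\tau|\le1-d$ and $\Re\tau\le1$, or $|\tau\mp i|\le2d$.

\medskip\textbf{Step 2.} The case $|\Im\tau|\le1-d$, $\Re\tau\le1$. Put
$F'=F+qW_0$. Then $v_h=(\tau+J)^{-1}(F'_h-\nabla_hq)$ and
\[
\partial_3q=-\tau v_3+F_3',\qquad
\partial_3v_3=\frac\tau{1+\tau^2}\Delta_hq-\dv_h(\tau+J)^{-1}F'_h.
\]
Define
\[
e(x_3)=\|q\|_{\dot H^{1/2}(\R^2)}^2+|1+\tau^2|\,\|v_3\|_{\dot H^{-1/2}(\R^2)}^2.
\]
By \eqref{eq:Pi}, $q$ and $|D_h|^{-1}v_3$ are integrals over $y_3$ of
$e^{-k|x_3-y_3|}$ times bounded horizontal multipliers applied to
$F'(\cdot,y_3)$, with $\Re k>0$. So $e$ is finite and tends to $0$ as
$x_3\to\infty$.

In $e'$, the terms not involving $F'$ carry the coefficient
$\bar\tau+\tau|1+\tau^2|/(1+\tau^2)$. It vanishes for $\Re\tau=0$, so it is
$O(\Re\tau)$. Hence
\[
|e'|\lesssim\Re\tau\,\|\nabla_hq\|_{L^2(\R^2)}\|v_3\|_{L^2(\R^2)}
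+e^{1/2}\|F'\|_{\dot H^{1/2}(\R^2)}.
\]
Now $\|qW_0\|_{H^{1/2}(\R^2)}\lesssim e^{1/2}$, and $F'$ is supported in $B$.
Gronwall's inequality starting from $x_3=+\infty$ and \eqref{eq:triv} give, with
$m_0=\la{\xi_h}^{1/2}$,
\[
\sup e\lesssim\Re\tau\,\|v\|^2+\|F\|_{H(m_0)}^2
\lesssim|\la{\rho_0F,v}|+\|F\|_{H(m_0)}^2.
\]
The formula for $v_h$ shows that
$|\la{\rho_0F,v}|\lesssim\|F\|_{H(m_0)}(\sup e^{1/2}+\|F\|_{H(m_0)})$. Thus
$\|\chi q\|_{H(m_0)}\lesssim\sup e^{1/2}\lesssim\|F\|_{H(m_0)}$, as required.

\medskip\textbf{Step 3.} A planar problem. Let
$\partial_\pm=\partial_1\pm i\partial_2$. For $\Im k>0$ let
$\mathcal G(k)=\chi_1\partial_+(\Delta_h+k^2)^{-1}\chi_1$, acting on
$L^2(\R^2)$. We have
\[
(\Delta_h+k^2)^{-1}=-\int_0^\infty e^{iks}\frac{\sin s|D_h|}{|D_h|}ds
=-\frac ik\int_0^\infty e^{iks}\cos(s|D_h|)\,ds.
\]
By the explicit planar wave kernel, the operators
$\nabla_h|D_h|^{-1}\sin s|D_h|$ and $\cos s|D_h|$, cut off on both sides by
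$\chi_1$, have norms $O(\la s^{-3})$ and $O(\la s^{-2})$. Therefore
$\chi_1(\nabla_h,k)(\Delta_h+k^2)^{-1}\chi_1$ is uniformly bounded, and
$\mathcal G$ extends to a Lipschitz family of compact operators on $\Im k\ge0$.

Fix $x_3$ and write $\varphi=\phi_0(\cdot,x_3)$. We claim that
\begin{equation}\label{eq:planar}
y\mapsto y-\mathcal G(k)(y\,\partial_-\varphi)\quad
\text{has a bounded inverse, uniformly in $k$ and $x_3$.}
\end{equation}
Suppose the image of $y$ is $y_0$, and put
$q=\partial_+(\Delta_h+k^2)^{-1}(y\,\partial_-\varphi)$. Then $y=y_0+\chi_1q$,
and $\psi=e^{-\varphi/2}q$ solves
\[
(\mathcal H-k^2)\psi=-e^{-\varphi/2}\partial_+(y_0\partial_-\varphi),\qquad
\mathcal H=\mathcal B^*\mathcal B,\quad
\mathcal B=e^{\varphi/2}\partial_-e^{-\varphi/2}.
\]
This is the factorization used in \cite{AC} for the Pauli operator
$\mathcal H=-\nabla_A^2+\frac12\Delta_h\varphi$, where
$\nabla_A=\nabla_h-\frac i2\nabla_h^\perp\varphi$.

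For large $|k|$ we use Morawetz's multiplier. Let $\Im k>0$ and
$(\mathcal H-k^2)\psi=F$, with $F$ supported in a fixed disc. Test with
$\nabla\la{x_h}\cdot\nabla_A\psi+\frac12\psi\Delta\la{x_h}$ and with
$\la{x_h}^{-3}\psi$. Since $\nabla^2\la{x_h}\ge\la{x_h}^{-3}$, we get
\[
\|\la{x_h}^{-\frac32}(\nabla_A\psi,k\psi)\|^2\lesssim
\|\la{x_h}^{-\frac32}\psi\|^2+\|F\|^2+|\Im k^2|\,\|\psi\|\|\nabla_A\psi\|.
\]
Testing with $\psi$ gives $|\Im k^2|\|\psi\|^2\le|\la{F,\psi}|$ and
$\|\nabla_A\psi\|^2\lesssim|k|^2\|\psi\|^2+|\la{F,\psi}|$. So the last term above
is $O(|k||\la{F,\psi}|)$. For large $|k|$ all the terms containing $\psi$ are
absorbed. The cut-off resolvent is thus uniformly bounded from $L^2$ to $H^1$,
and by duality from $H^{-1}$ to $L^2$. This proves \eqref{eq:planar} for large
$|k|$.

For bounded $k$, by compactness and the Fredholm alternative it suffices to
prove injectivity on $\Im k\ge0$. Let $y_0=0$. If $\Im k>0$, then $\psi=0$
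because $\mathcal H\ge0$. If $k\in\R\setminus\{0\}$, then $\psi$ satisfies the
radiation condition. Its flux through large circles vanishes because
$\mathcal H$ is symmetric. By Rellich's lemma $\psi$ has compact support, and by
unique continuation $\psi=0$. If $k=0$, then $q\to0$ at infinity and
$\partial_-(e^{-\varphi}q)=0$, so $q=0$ by Liouville's theorem. This proves
\eqref{eq:planar}.

\medskip\textbf{Step 4.} The thresholds. Let $|\tau-i|\le2d$; the other sign
follows by complex conjugation. Write $-1-\tau^{-2}=\beta^2$ with $\Im\beta>0$,
so that $|\beta|\lesssim\sqrt d$. Then
$\mathcal P=\tau^2(\Delta_h+\beta^2|D_3|^2)$ and
$\dv_hF_h-i\curl_hF=\partial_+(F_1-iF_2)$. By \eqref{eq:Pi} and the bounds at
the start of Step 3,
\[
\cT y=\chi_2\,\mathcal G(\beta|D_3|)(y\,\partial_-\phi_0)+O_{L^2}(|\beta|\|y\|).
\]
Since $\mathcal G$ is Lipschitz, Young's inequality in $\xi_3$ shows that
$[\mathcal G(\beta|D_3|),a]$ has norm $O(|\beta|)$ whenever $a(x_3)$ is a
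constant plus a $C_c^\infty$ function. In particular $\chi_2$ may be dropped.

Take a finite partition of unity $\{a_j(x_3)\}$ of this type, so fine that
$\phi_0$ is $C^1$-close to one slice $\phi_0(\cdot,z_j)$ on $\supp a_j$. By
Plancherel's theorem in $x_3$, \eqref{eq:planar} applies to $a_jy$ with this
slice. Absorbing the error from freezing the coefficient, we get
\[
\|a_jy\|\lesssim\|(1-\cT)y\|+|\beta|\|y\|.
\]
We sum over $j$ and choose $d$ small. This gives the bound on $L^2$.
\end{proof}

\subsection{Local smoothing for variable density}

Let $\bP^\#_\nu=(1-\bD_\nu J)\nabla\Delta^{-1}$. Since
$\Pi(\tau)=\Delta^{-1}\dv(1-J(\tau-L)^{-1}\PP)$, the Laplace symbol of $\bP^\#$
is $-\Pi_-(\bar\tau)^*$, where $\Pi_-$ is $\Pi$ with $J$ replaced by $-J$. Lemma
\ref{lem:free} and Proposition \ref{prop:res} also hold for $\Pi_-$, by
reflection.

A bounded holomorphic symbol on $\Re\tau>0$ defines a causal bounded operator on
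$L^2$ in time. Hence $1-\chi\bP_\nu W_0$ and, by duality,
$1+W_0\cdot\bP^\#_\nu\chi$ are invertible on $L^2(I;H(m))$, uniformly in $I$ and
$\nu\ge0$. By \eqref{B4} and a Neumann series, $W_0$ may be replaced by $W(t)$.
With norms in $L^2(I;H(m))$ we obtain
\begin{align}
q=q^0+\bP_\nu(qW)&\quad\Longrightarrow\quad\|wq\|\lesssim\|wq^0\|,\label{eq:inv1}\\
y=y^0-\bP^\#_\nu(W\cdot y)&\quad\Longrightarrow\quad\|wy\|\lesssim\|wy^0\|.\label{eq:inv2}
\end{align}

\begin{proposition}\label{prop:smooth}
Suppose that on $I_T$
\[
\partial_tv+Jv+\nabla q-qW=H+F,\qquad\dv v=0,\qquad\supp F\subset B,
\]
with $v,\nabla q,H,F\in C_tH^\infty$. Then for every $t\in I_T$,
\begin{multline*}
\int_T^t\big(\|wv\|_X^2+\|wq\|_Y^2\big)\lesssim\|v(T)\|_{H^{1/2}}^2
+\int_T^t\Big(\frac{\e_1}T\|v\|_{H^1}^2
+\frac T{\e_1}\big(\|H\|^2+h^2\|v\|^2\big)\\
+\|\dv H\|^2+\log^2(2T)\|F\|_Y^2\Big).
\end{multline*}
\end{proposition}

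\begin{proof}
For dyadic $K\ge1$ let $m=(K/\la\xi+\la\xi/K)^{-2}$ and $\nu=\e_1K/T$. The
weights $m$ and $m\mu^{\pm1}$ are admissible uniformly in $K$. All time norms
below are over $[T,t]$. Adding $\nu v$ to both sides of the equation gives
$q=q^0+\bP_\nu(qW)$, where
\[
q^0=\Delta^{-1}\dv H-(\cC v^0)_3+\bP_\nu F,\qquad
v^0=e^{(\cdot-T)(L-\nu)}v(T)+\bD_\nu(H+\nu v).
\]
The momentum $y=\rho v$ satisfies $\dv y=-W\cdot y$ and
\[
(\partial_t+\nu+J)y+\nabla(\rho q)=\rho(H+\nu v+F)+\rho_tv=:F''.
\]
Write $y=\PP y+\nabla\Delta^{-1}\dv y$ and solve for $\PP y$. This gives
\[
y=y^0-\bP^\#_\nu(W\cdot y),\qquad
y^0=e^{(\cdot-T)(L-\nu)}\PP y(T)+\bD_\nu F''.
\]
By \eqref{eq:inv1}, \eqref{eq:inv2} and Lemmas \ref{lem:kato} and
\ref{lem:free},
\begin{multline*}
\|wv\|_{L^2H(m\mu)}^2+\|wq\|_{L^2H(m/\mu)}^2\lesssim\|v(T)\|_{H(m)}^2
+\nu\|v\|_{L^2H(m)}^2\\+\nu^{-1}\|(H,\rho_tv)\|_{L^2H(m)}^2
+\|w\Delta^{-1}\dv H\|_{L^2H(m/\mu)}^2+\log^2(2T)\|F\|_{L^2H(m/\mu)}^2.
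\end{multline*}
Multiply by $K$ and sum, using $\sum_KK^jm^2\sim\la\xi^j$ for $j=0,1,2$. To
finish, note that $|\rho_t|\lesssim h$ and
$\|w\Delta^{-1}\dv H\|_{H^2}\lesssim\|H\|+\|\dv H\|$.
\end{proof}

\section{Time decay of the solution}\label{sec:decay}

\subsection{The pressure}

\begin{lemma}\label{lem:pressure}
We have $\|g\|_{L^2(I_T)}\lesssim\e^{1-\delta}T^{-1+\alpha+\delta}$.
\end{lemma}

\begin{proof}
In this proof time norms are taken over $[1,\min(2T,T_*)]$, and $t_0=1$. Since
$[R_1,\partial_3]=\partial_2$ and $[R_2,\partial_3]=-\partial_1$, the operators
\[
\cZ_1=\cR_1-t\partial_2\cC,\qquad\cZ_2=\cR_2+t\partial_1\cC
\]
commute with $\partial_t-L$, as well as with $\PP$ and $\cC$. For divergence
free $v$ we have $v_3=\curl_h\cC v$, and so
\begin{equation}\label{eq:Z}
t\,v_3=\sum_{j=1,2}(\cZ_jv-\cR_jv)_j,\qquad
t\,(\cC v)_3=\sum_{j=1,2}(\cC\cZ_jv-\cR_j\cC v)_j.
\end{equation}
Write $Mv=(v_3,(\cC v)_3)$, and note that
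$\|\la x^{-2}(v,\cC v)\|_{H^{k-1}}\lesssim[v]_{\la\xi^k}$.

Let $u^1=e^{(t-1)L}u(1)-\bD\cN$. By \eqref{eq:proj},
\[
u=u^1+\bD(\pi W),\qquad\pi=\pi^1+\bP(\pi W),\qquad
\pi^1=-(\cC u^1)_3-\Theta-\Delta^{-1}\dv\cN.
\]
We have $\|\cZ_j\PP\cN\|_{H^{-1}}\lesssim\|(t+|x|)\cN\|$. Apply Lemma
\ref{lem:kato} to $u^1$ and to $\cZ_ju^1$, and use \eqref{eq:Z} and
\eqref{eq:N}. This gives $\|wtMu^1\|_{L^2H^{-2}}\lesssim\e T^\alpha$. Moreover
$\|w\Theta\|\lesssim h^2$ and $\|w\Delta^{-1}\dv\cN\|\lesssim\|\cN\|$. By
\eqref{B1} and \eqref{eq:N},
\[
\|wt\pi^1\|_{L^2H^{-2}}\lesssim\e T^\alpha.
\]
In particular $\|w\pi\|_{L^2H^{-2}}\lesssim\e T^\alpha$, by \eqref{eq:inv1}.

Next let $F$ be supported in $B$. The identity $\cZ_j\bD=\bD\cZ_j$ shows that
$[t,M\bD]F$ is a sum of components of $[\bD,\cR_j]F$ and $[\cC\bD,\cR_j]F$. By
the last bound in Lemma \ref{lem:kato},
\[
\|w[t,M\bD]F\|_{L^2H^{-5}}\lesssim\log(2T)\|F\|_{L^2H^{-2}}.
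\]
The operator $-[t,\bP]$ is the second component of $[t,M\bD]$. So we may apply
\eqref{eq:inv1} to
\[
t\pi=t\pi^1+[t,\bP](\pi W)+\bP(t\pi W)
\]
and get $\|wt\pi\|_{L^2H^{-5}}\lesssim\e T^\alpha\log2T$. Similarly,
$tMu=tMu^1+[t,M\bD](\pi W)+M\bD(t\pi W)$ gives
$\|wtu_3\|_{L^2H^{-7}}\lesssim\e T^\alpha\log^22T$. The lemma follows by
interpolation with \eqref{eq:crude}.
\end{proof}

\subsection{The velocity}

\begin{lemma}\label{lem:velocity}
The bounds \eqref{B1} and \eqref{B2} hold with $\e^{9/10}$ in place of $\e_1$.
\end{lemma}

\begin{proof}
Let $y\ge0$ be supported in $I_{T'}$ with $T'\le T$. Distinguishing the cases
$T'\le T/4$ and $T'\ge T/2$, we find
\begin{equation}\label{eq:conv}
\begin{aligned}
\|\la\cdot^{-1}*y\|_{L^2(I_T)\cap L^\infty(I_T)}&\lesssim
T^{-1/2}(T')^{1/2}\log(2T')\|y\|_{L^2},\\
\|\la\cdot^{-1/6}*y\|_{L^\infty(I_T)}&\lesssim T^{-1/6}(T')^{1/2}\|y\|_{L^2}.
\end{aligned}
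\end{equation}
Split \eqref{eq:duh} as $V=V^0-\sum_{T'\le T}V_{T'}$, where
\begin{gather*}
V^0=\cK(t-1)*u(1)+\int_1^t\cK(t-s)*(\pi W)\,ds,\\
V_{T'}=\int_{I_{T'}\cap[1,t]}\cK(t-s)*\cN\,ds.
\end{gather*}
Since $\|\Gamma^{\le10}(\pi W)\|_{L^1}\lesssim g$, Lemmas \ref{lem:kernel} and
\ref{lem:pressure} together with \eqref{eq:conv} show that $\Gamma^{\le10}V^0$
obeys \eqref{B1} and \eqref{B2} with constant $O(\e^{1-\delta})$. They also give
$\|V^0\|_*\lesssim\e^{1-\delta}T^{-1/6}$.

\smallskip\emph{Proof of \eqref{B2}.} By the second bound of Lemma
\ref{lem:kernel}, \eqref{eq:N} and \eqref{eq:conv},
\[
\sum_{T'\le T^{2/3}}\|\la x^{-1}V_{T'}\|_{L^2_TL^2}
\lesssim\e T^{-\frac12+\frac23(\alpha+\delta)}\log^22T.
\]
For $T'>T^{2/3}$ we use local smoothing. Since $L$ commutes with dilations,
Lemma \ref{lem:kato} implies
\[
\|\nabla\Delta^{-1}e^{tL}\PP F\|_{L^2(\R\times\{|x|\le R\})}\lesssim R\|F\|,
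\qquad R>0.
\]
Hence the region $|x|\le T^2$ contributes at most
\[
\log(2T)\sum_{T'>T^{2/3}}\|\cN\|_{L^1_{T'}L^2}
\lesssim\e T^{-\frac23(1-\alpha)}\log2T\lesssim\e T^{-1/2}.
\]
The region $|x|\ge T^2$ contributes $O(\e T^{-1})$, because $\|\cK\|\lesssim1$.
Thus $\|\la x^{-1}V\|_{L^2_TL^2}\lesssim\e^{1-\delta}T^{-\frac12+\frac34\alpha}$,
and interpolation gives the claim.

\smallskip\emph{Proof of \eqref{B1}.} The third bound of Lemma \ref{lem:kernel},
\eqref{eq:N} and \eqref{eq:conv} give
$\|V\|_*\lesssim\e^{1-\delta}T^{-1/6+\alpha+\delta}$ on $I_T$. By interpolation,
$\|U\|_*\lesssim\e^{2/3}T^{-1/7}$. By Lemma \ref{lem:null},
\[
\sup_x\int\varpi(x-y)|\cN(s,y)|\,dy\lesssim s^{-1}\|U\|_*\|G\|,
\]
and the norm of the right side in $L^2(I_{T'})$ is
$O(\e(T')^{-1/2-1/7+\alpha})$. Let $Z$ be the space
$L^2_TL^\infty\cap L^\infty_TL^\infty$ with its norm multiplied by $T^{1/2}$.
The pointwise kernel bound and \eqref{eq:conv} yield
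\[
\|V_{T'}\|_Z\lesssim\e(T')^{-1/8}.
\]
On the other hand, $\cN$ may be replaced by $u\cdot\nabla u$ in the definition
of $V_{T'}$. Then \eqref{eq:crude} and $|\cK|\lesssim\la t^{-1}$ give
$\|\Gamma^{\le N-2}V_{T'}\|_Z\lesssim(T'/\e)^C$. By interpolation,
$\|\Gamma^{\le10}V_{T'}\|_Z\lesssim\e^{1-\delta}(T')^{-1/9}$. This is summable
in $T'$.
\end{proof}

\subsection{The density}

\begin{lemma}\label{lem:density}
We have $\supp\phi(t)\subset\frac34B$ and
\begin{equation}\label{eq:cauchy}
\|\phi(t)-\phi(T)\|_{H^{20}}\lesssim\e^{1/2}T^{-1/4},\qquad t\in I_T.
\end{equation}
In particular $\|\phi(t)-\phi_0\|_{H^{20}}\lesssim\e^{1/2}$.
\end{lemma}

\begin{proof}
Let $x(t)$ be a particle path starting in $\supp\phi_0$. By \eqref{B4} it stays
in $B$. Along it $\dot u=-Ju-b\nabla p$, and so
\[
\dot x=J\dot u+Jb\nabla p+u_3e_3.
\]
The displacement during $I_T$ is therefore
$\lesssim\|h\|_{L^\infty(I_T)}+\|g\|_{L^1(I_T)}\lesssim\e_1T^{-1/3}$. Summing
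over $T$ gives the claim on the support. Since $\phi$ is transported and
uniformly Lipschitz, $\|\phi(t)-\phi(T)\|\lesssim\e_1T^{-1/3}$. Interpolation
gives \eqref{eq:cauchy}.
\end{proof}

\section{Propagation of the Gevrey norm}\label{sec:gev}

We work on a fixed interval $I_T$. Sums run over $n\ge N$, and $o(1)$ denotes a
quantity that tends to $0$ with $\e$, uniformly in $T$ and $T_*$. Define
\begin{gather*}
\ell_n=\|w\nabla^{n-1}u\|_X+\|w\nabla^{n-1}\pi\|_Y,\qquad P_n=c_n\ell_n,\qquad
P_*=\sup_{n\ge N}P_n,\\
\cS^2=\int_{I_T}\sum nP_n^2,\qquad\cD^2=\int_{I_T}\gamma\sum n(E_n^2+A_n^2).
\end{gather*}
For a sequence $(Z_n)$ put $\wt Z_n=\sum_{N\le i\le n+2}2^{-|n-i|/20}Z_i$. Then
$\sum n^a\wt Z_n^2\lesssim\sum n^aZ_n^2$ for $a=0,1$.

Let $d_i=\lambda^i/(i!)^\kappa$ and $K_n=n^\kappa/\lambda$. Then
$c_{n-1}=K_nc_n$, and
\begin{equation}\label{eq:binom}
c_n\binom ni=c_{n-i}\,d_i\binom ni^{1-\kappa},\qquad
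\binom ni^{1-\kappa}\lesssim
\begin{cases}2^{-i/8},&0\le i\le n/2,\\ n^{-1}2^{-i/8},&8\le i\le n/2.\end{cases}
\end{equation}
Here we used $\kappa\ge\frac54$ and $\binom ni\ge(n/i)^i$. The condition
$\kappa<\frac43$ enters through
\begin{equation}\label{eq:K}
K_n^{3/2}=\lambda^{-3/2}n^{2-\vartheta}\le\lambda^{-3/2}T^{-4\alpha}\,n(n+T^{1/4}).
\end{equation}
Set $\bar h=h+\e/T$. Since $\lambda\sim(\e/T)^\delta$, \eqref{eq:gamma} and
\eqref{eq:K} give
\begin{equation}\label{eq:small}
\bar h+\frac T{\e_1}\bar h^2\lesssim\e_1\gamma,\qquad
\frac{gK_n^{3/2}}{\sigma_n}\lesssim\e^{1/5}T^{-\alpha}n\gamma^{1/2}.
\end{equation}

\subsection{Commutator estimates}

\begin{lemma}\label{lem:low}
For all $j\ge0$,
\begin{gather*}
d_j\|\nabla^ju\|_{W^{1,\infty}}\lesssim\la j^C\bar h,\qquad
d_j\|\nabla^j\phi\|_{H^6}\lesssim\la j^C,\\
d_j\|w\nabla^j\pi\|_{H^6}\lesssim\la j^C\big(g+\mathbf 1_{j>8}(\e/T)^{10}P_*\big).
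\end{gather*}
\end{lemma}

\begin{proof}
If $j\ge N/2$ and $0\le i\le7$, then
$d_j\lesssim\la j^C\lambda^{N/2-7}c_{\max(N,j+i)}$. Moreover
$\lambda^{N/2-7}\le(\e/T)^{100}$. In this range the bounds follow from
\eqref{B5}, \eqref{eq:XY} and Sobolev embedding. For $j<N/2$ use the
interpolation inequality
$\lambda^j\|\nabla^jF\|_Z\lesssim\|F\|_Z+\lambda^{N/2}\|\nabla^{N/2}F\|_Z$, with
$Z=W^{1,\infty}$ or $H^6$ and $F=u$, $\phi$ or $w\pi$. For $j\le8$ the last
bound holds by the definition of $g$.
\end{proof}

Apply $\nabla^n$ to \eqref{eq:main}. In the terms of $\nabla^n(\pi\nabla\phi)$
where most derivatives fall on $\phi$, we move the gradient outside. With the
Leibniz sums written schematically, this gives
\begin{equation}\label{eq:high}
(\partial_t+J)\nabla^nu+(\nabla-W)(\nabla^n\pi-r_n)=H_n+F_n,
\end{equation}
where $H_n=-\nabla^n(u\cdot\nabla u)$ and
\begin{align*}
r_n&=\sum_{j>n/2}\binom nj\nabla^j\phi\,\nabla^{n-j}\pi,\\
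F_n&=\sum_{1\le j\le n/2}\binom nj\nabla^jW\,\nabla^{n-j}\pi
-\sum_{j>n/2}\binom nj\nabla^j\phi\,\nabla^{n-j}\nabla\pi+Wr_n.
\end{align*}
Both $r_n$ and $F_n$ are supported in $B$. Put
$\mathfrak f_n=\|F_n\|_Y+\|r_n\|_Y$.

\begin{lemma}\label{lem:comm}
For $n\ge N$,
\begin{gather}
n^{-1}c_n\|[\nabla^n,u\cdot\nabla]u\|+c_n\|H_{n-1}\|+c_n\|\dv H_{n-1}\|
\lesssim\bar h\wt E_n,\label{eq:c1}\\
\sigma_nc_n\|[\nabla^n,u\cdot\nabla]\phi\|\lesssim
\e^{1/5}n\big(\gamma\wt A_n+\gamma\wt E_n+\gamma^{1/2}\wt P_n\big)
+\e\gamma\mathbf 1_{n\le2N}.\label{eq:c2}
\end{gather}
Moreover,
\begin{gather}
\int_{I_T}\sum n^{-1}c_n^2\mathfrak f_n^2\lesssim\cS^2+o(1)\cD^2+\e,\label{eq:c3}\\
\log^2(2T)\int_{I_T}\mathfrak f_{N-1}^2\lesssim o(1)(\cS^2+\cD^2)+\e.\label{eq:c4}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{eq:c1}.} Note that
$\|H_{n-1}\|\le\|\nabla^n(u\otimes u)\|$ and
$\dv H_{n-1}=-\nabla^{n-1}(\partial_ku_l\partial_lu_k)$. For $n\le2N$ the bounds
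are the usual Moser estimates. For $n>2N$, the factor with more derivatives in
each Leibniz term has at least $N$ of them. We put it in $L^2$, put the other
factor in $L^\infty$, and use \eqref{eq:binom} and Lemma \ref{lem:low}. For the
commutator terms $\binom nj\nabla^ju\,\nabla^{n-j+1}u$ with $1\le j\le n/2$ we
first write $\binom nj\le n\binom n{j-1}$. This accounts for the factor $n$.

\smallskip\emph{Proof of \eqref{eq:c2}.} We argue in the same way, using
$\sigma_n\le2\sigma_{n-i}$ for $i\le n/2$. When $n\le2N$ we replace $u$ by
$\chi u$ and note that $\|\chi u\|_{H^n}\lesssim\|w\nabla^nu\|+h$. The left side
of \eqref{eq:c2} is then
\[
\lesssim n\bar h\wt A_n+\sigma_n\sum_{N\le k\le n}2^{-(n-k)/10}c_k\|w\nabla^ku\|
+\sigma_nh\mathbf 1_{n\le2N}.
\]
The first and last terms are acceptable by \eqref{eq:small}. If $n\ge T^{1/4}$,
then $\sigma_n\lesssim\e^{1/4}n\gamma$, and we use
$c_k\|w\nabla^ku\|\lesssim E_k$. If $n<T^{1/4}$, we use
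\[
\|w\nabla^ku\|^2\le\|w\nabla^ku\|_{H^{-1/2}}\|w\nabla^ku\|_{H^{1/2}}
\lesssim\ell_{k+1}(\ell_{k+1}+\ell_{k+2}).
\]
The middle term is then $O(\sigma_nK_n^{3/2}\wt P_n)$, and
$\sigma_nK_n^{3/2}\lesssim\e^{1/5}nT^{-1/2}$ by \eqref{eq:K}.

\smallskip\emph{Proof of \eqref{eq:c3}.} Multiplication by an $H^4$ function is
bounded on $Y$ and on $H^{3/2}$. Let $n>2N$. In the terms with $j\le n/2$ we put
the pressure in $Y$. By \eqref{eq:binom} and Lemma \ref{lem:low}, they contribute
to $c_n\mathfrak f_n$ at most
\[
\sum_jnc_n\binom n{j-1}\|\nabla^{j-1}\phi\|_{H^6}\,\ell_{n-j+1}\lesssim n\wt P_n.
\]
In the other terms write $i=n-j<n/2$ and put the density in $H^{3/2}$. We have
\[
c_{n-i}\|\nabla^{n-i}\phi\|_{H^{3/2}}\lesssim
K_n^{3/2}\sigma_n^{-1}(A_{n-i}+A_{n-i+2}),
\]
and this is multiplied by $\binom ni^{1-\kappa}d_i\|w\nabla^i\pi\|_{H^6}$. We
apply Lemma \ref{lem:low}. For the part containing $g$ we use \eqref{eq:small}.
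The part containing $P_*$ occurs only for $i>8$, where \eqref{eq:binom} supplies
a factor $n^{-1}$; for it we use \eqref{eq:K}. Thus
\begin{equation}\label{eq:fn}
c_n\mathfrak f_n\lesssim n\wt P_n+\e^{1/5}n\gamma^{1/2}\wt A_n+T^{-1}P_*\wt A_n
+g\mathbf 1_{n\le2N}.
\end{equation}

Now let $N-1\le n\le2N$. Up to a factor $W$, each term of $F_n$ and $r_n$ has
the form $\nabla^a\phi\,\nabla^i(\chi\pi)$ with $a+i\le n+1$, $a\le n$ and
$i\le n-1$. Split the convolution of the Fourier transforms according to which
frequency is larger. Young's inequality gives
\begin{equation}\label{eq:tame}
\mathfrak f_n\lesssim\|\la D^{n-1}(w\pi)\|_Y+g\|\phi\|_{H^{n+3/2}}.
\end{equation}
For $n\ge N$ the first term is $O(\ell_n+g)$. Since $\phi$ is supported in $B$,
the second is $O(g\|\nabla^n\phi\|_{H^{3/2}})$. So \eqref{eq:fn} holds for all
$n\ge N$. As $\sum\wt A_n^2\lesssim T$ by \eqref{B5}, this implies
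\eqref{eq:c3}.

\smallskip\emph{Proof of \eqref{eq:c4}.} Take $n=N-1$ in \eqref{eq:tame}. By
interpolation and \eqref{eq:small},
\[
\mathfrak f_{N-1}\lesssim\iota P_N+\iota^{-N}g
+\e^{1/5}T^{-\alpha}\gamma^{1/2}\wt A_N,\qquad0<\iota<1.
\]
Choose $\iota=(\e/T)^{1/(4N)}$ and use \eqref{B3}.
\end{proof}

\subsection{The energy estimate}

\begin{lemma}\label{lem:gevrey}
We have $\sup_{I_T}\cE\le2\cE(T)$. Consequently $\cE\lesssim\e^{1/2}T$ on $I_T$.
\end{lemma}

\begin{proof}
Recall that $\cE\ge\e^{1/2}$, so that $\e=o(1)\cE(T)$.

\medskip\textbf{Step 1.} Local norms. Apply Proposition \ref{prop:smooth} to
\eqref{eq:high} with $n-1$ in place of $n$. The resulting inequality holds for
every upper limit $t$, and $c_n^2$ is nonincreasing. By the layer cake formula
we may therefore insert the weight $nc_n^2$ in all the time integrals. We then
sum over $n$ and examine the right side.

For $n>N$ the data term is
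\[
nc_n^2\|\nabla^{n-1}u\|_{H^{1/2}}^2\lesssim nK_n^{-1}E_{n-1}(E_{n-1}+E_n),
\]
and $nK_n^{-1}\le\lambda$. For $n=N$ it is $O(\iota E_N^2+\iota^{-2N}\e^2)$,
and we take $\iota=\e^{1/(4N)}$. So the data contribute $o(1)\cE(T)$.

By \eqref{eq:c1} and \eqref{eq:small}, the terms containing $v$ and $H$
contribute $O(\e_1\cD^2+\e)$.

For $n>N$, the terms $F_{n-1}$ and $r_{n-1}$ contribute the integral of
\[
\log^2(2T)\,nc_n^2\mathfrak f_{n-1}^2
\le\lambda^2\log^2(2T)\,n^{-1}c_{n-1}^2\mathfrak f_{n-1}^2,
\]
and $\lambda\log2T=o(1)$. We use \eqref{eq:c3} for these terms and \eqref{eq:c4}
for $n=N$. Since $\cS$ is finite, we may absorb $o(1)\cS^2$ and conclude that
\begin{equation}\label{eq:S}
\cS^2\le o(1)\big(\cE(T)+\cD^2\big).
\end{equation}

\medskip\textbf{Step 2.} Energies. Test \eqref{eq:high} with $\rho\nabla^nu$.
The pressure term vanishes because $\rho(\nabla-W)q=\nabla(\rho q)$. By
\eqref{eq:XY}, $|\la{\rho\nabla^nu,F_n}|\lesssim\ell_n\mathfrak f_n$. Since
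$\dot c_n=-\delta(\log2)(n-N)\gamma c_n$, we obtain
\begin{multline*}
\frac12\frac d{dt}(E_n^2+A_n^2)+\delta(\log2)(n-N)\gamma(E_n^2+A_n^2)\\
\lesssim E_nc_n\|[\nabla^n,u\cdot\nabla]u\|
+A_n\sigma_nc_n\|[\nabla^n,u\cdot\nabla]\phi\|+P_nc_n\mathfrak f_n.
\end{multline*}
Sum over $n$ and integrate. By Lemma \ref{lem:comm} and Cauchy-Schwarz, the
right side contributes $O(\cS^2)+o(1)\cD^2+O(\e)$. By \eqref{eq:S} this is
$o(1)(\cE(T)+\cD^2)$. Finally, $\int_{I_T}\gamma\le1$ implies
\[
\cD^2\le N\sup_{I_T}\cE+\int_{I_T}\gamma\sum(n-N)(E_n^2+A_n^2).
\]
For small $\e$ it follows that $\cD^2\lesssim\cE(T)$, and then that
$\sup_{I_T}\cE\le2\cE(T)$.

The energy does not jump upward at dyadic times. By \eqref{eq:data},
$\cE(1)\lesssim\e^{1/2}$. The second claim follows by induction on $T$.
\end{proof}

This completes the proof of Proposition \ref{prop:boot}, and hence of Theorem
\ref{thm:main}.

\appendix
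\section{Appendix}

\subsection{Interpolation estimates}

\begin{lemma}\label{lem:interp}
Let $Z$ be a Banach space of functions on which the flows $e^{s\Gamma}$,
$|s|\le1$, are uniformly bounded. Then for $0\le k\le n$,
\[
\|\Gamma^{\le k}F\|_Z\lesssim\|F\|_Z^{1-k/n}\|\Gamma^{\le n}F\|_Z^{k/n}.
\]
This applies to the norms $\|F\|_{L^p}$, $\|\la x^{-1}F\|$ and $\|F\|_*$, and to
their Lebesgue norms in time. Moreover,
\begin{equation}\label{eq:GN}
\|\Gamma^{\le k}F\|_{L^{2n/k}}\lesssim\|F\|_{L^\infty}^{1-k/n}\|\Gamma^{\le n}F\|^{k/n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $a_k$ be the left side of either inequality. It suffices to show
$a_k^2\lesssim a_{k-1}a_{k+1}$, since then $\log a_k$ becomes convex after a
multiple of $k^2$ is added. In the first case, Taylor's formula gives
$\|\Gamma F\|_Z\lesssim s^{-1}\|F\|_Z+s\|\Gamma^2F\|_Z$ for $0<s\le1$, and we
optimize in $s$. In the second case we argue as in \cite[Lemma 5.3]{GHPW}. Each
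$\Gamma$ has constant divergence, so integration by parts gives
$\|\Gamma F\|_{L^q}^2\lesssim\|F\|_{L^{q_1}}\|\Gamma^{\le2}F\|_{L^{q_2}}$ for
$2/q=1/q_1+1/q_2$ and $q\ge2$. We apply these two inequalities to
$\Gamma^{\le k-1}F$.
\end{proof}

\subsection{Persistence of Gevrey regularity}

\begin{lemma}\label{lem:persist}
On every compact time interval on which the solution is smooth, there is $R$
such that $\|\nabla^n(u,b,\phi,\nabla p)\|\le R^n(n!)^{\kappa_0}$ for all
$n\ge1$.
\end{lemma}

\begin{proof}
Constants here may depend on the solution and on the interval, but not on $n$.
The data $b,\phi$ are analytic functions of $\rho_0$, so they are Gevrey of
order $\kappa_0$. Put
\[
y_n=\|\nabla^n(u,b,\phi)\|_{H^3},\quad z_n=\|\nabla^{n+1}p\|_{H^3},\quad
x_n=y_n+z_{n-1},
\]
and $\Sigma_n=\sum_{j=1}^n\binom njy_jx_{n+1-j}$. We use the $H^3$ transport and
elliptic estimates, the algebra property of $H^3$, and the identity
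$\dv(u\cdot\nabla\nabla^nu)=\dv(\nabla^nu\cdot\nabla u)$. They give
\[
\dot y_n\lesssim y_n+\Sigma_n,\qquad z_n\lesssim y_n+\Sigma_n.
\]
Let $R=R_0e^{R_1t}$ and $M_n=R^{n-3/2}(n!)^{\kappa_0}n^{-2}$. We show by
induction that $x_n\le M_n$ for $n\ge2$. The case $n=2$ holds for large $R_0$.

Suppose the bound holds below $n$. For $2\le j\le n-1$ we have
$\binom nj(j!(n+1-j)!)^{\kappa_0}\le n(n!)^{\kappa_0}$. Hence
\[
\Sigma_n\lesssim nx_n+nR^{-1/2}M_n,\qquad z_{n-1}\lesssim nM_{n-1}\lesssim M_n/R.
\]
Thus $\dot y_n\lesssim ny_n+nR^{-1/2}M_n$, while
$\dot M_n=(n-\frac32)R_1M_n$. If $R_0$ and $R_1$ are large, independently of
$n$, then $y_n\le M_n/2$ initially and hence throughout the interval. Also
$z_{n-1}\le M_n/2$. This closes the induction.
\end{proof}

\end{document}
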